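\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\bV}{\mathbf V}
\newcommand{\bI}{\mathbf I}
\newcommand{\bS}{\mathbf S}
\newcommand{\be}{\mathbf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\bq}{\mathbf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Sym}{\operatorname{Sym}}
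\newcommand{\bM}{\overline{\mathcal M}}

\title[The conifold gap without positivity]{The conifold gap for Calabi--Yau hypersurfaces without positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gromov--Witten potentials of a Calabi--Yau hypersurface in a fourfold without holomorphic $3$-forms are shown to continue meromorphically to a non-archimedean disc, in every genus and for any normal bundle. If the hypersurface is anticanonical in a fourfold built from projective bundles and blow-ups, the disc contains a conifold point, and the conifold gap holds there in all genera.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some history}
The quantum Lefschetz theorem \cite{CG} computes genus zero invariants of a nef hypersurface $D\subset X$ from those of $X$. (See \cite{Wa} for non-convex complete intersections in toric stacks.) Fan and Lee \cite{FL} reached genus $g$ by localization on the deformation to the normal cone, for curve classes $\ell$ with $D\cdot\ell>2g-2$. They asked for a generating function form of their relations, with the predictions of \cite{BCOV} for Calabi--Yau threefolds in view.

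There are two main predictions. The first is that certain Feynman sums of the potentials $F_g$ continue meromorphically beyond the large volume region. For the quintic, see \cite{CGL,GJR}. The second is the \emph{conifold gap} \cite{GV,HKQ}. At a conifold point, with suitably normalized vanishing period $a$, one should have
\begin{equation}\label{e:gap}
F_g=\frac{B_{2g}}{2g(2g-2)}\,a^{2-2g}+\text{regular}\qquad(g\ge2).
\end{equation}
The gap was proved for local $\Pp^2$ by Brini \cite{Br}, and for topological recursion on toric mirror curves in \cite{FCCZ}. Chang, Guo, You and Zhang \cite{CGYZ} proved it for the quintic and the weighted hypersurfaces of degrees $6$, $8$ and $10$. A version for categorical enumerative invariants is in \cite{CEI}.

The four compact threefolds of \cite{CGYZ} have one K\"ahler parameter and an explicit Picard--Fuchs equation, and the proof uses that equation. Many Calabi--Yau threefolds are instead constructed by resolving singularities. They come as hypersurfaces which are not nef, so the quantum Lefschetz theorem does not apply even in genus zero. Some are rigid and have no mirror manifold. For such threefolds the existence of a conifold point is part of the problem.

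\subsection{The gap without positivity}
A \emph{Calabi--Yau threefold} is a smooth connected projective threefold with trivial canonical bundle and $h^{1,0}=0$.

\begin{defn}\label{d:tower}
A \emph{tower} is a variety obtained from $X_0$ by finitely many operations of two kinds: taking the projectivization of a vector bundle, and blowing up a smooth subvariety. Here $X_0$ is a point, or more generally a Fano manifold for which small quantum multiplication by $c_1$ has a simple eigenvalue on $H^{\ev}(X_0)$ at some value of the parameters.
\end{defn}

The bundles and the centres are arbitrary. In particular a tower need not be Fano or toric, and its quantum cohomology need not be semisimple.

\begin{thm}\label{t:main}
Let $D$ be a Calabi--Yau threefold which is an anticanonical divisor in a tower. Then the Gromov--Witten potentials of $D$ continue to a conifold point. There, the gap \eqref{e:gap} holds for every $g\ge2$, together with
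\[
F_0=\tfrac12a^2\log a+\text{regular},\qquad F_1=-\tfrac1{12}\log a+\text{regular}.
\]
\end{thm}

The precise statements are Theorems~\ref{t:cont} and~\ref{t:gap}. They involve all $h^{1,1}(D)$ K\"ahler parameters. They apply to the Borcea--Voisin threefolds other than the Enriques type, to double octic arrangements, to the standard resolutions of Weierstrass models over rational surfaces, and to Schoen's rigid quintic (Section~\ref{s:ex}).

\begin{rmk}
We indicate the method and its sources.
\begin{enumerate}
\item We use the master space of \cite{FL}. Its invariants are Laurent polynomials in the Novikov variable $q$ of the exceptional fibre, so they make sense near $q=1$. The theory of $D$ is a summand. We recognize it by its holomorphic $3$-form, in the spirit of \cite{KKPY}.
\item A version of Rouch\'e's theorem shows that this summand collides with a summand of rank one. We deduce the conifold singularity from the collision, without any explicit differential equation. The input is the genus zero decomposition theorems of \cite{Ir,IK}.
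\item As in \cite{CGYZ}, all graphs with edges drop out after a change of frame, and the pole of $F_g$ is opposite to that of a translated point theory. The gap then follows from the regularity of monodromy invariant insertions. This is also the mechanism of \cite{CEI}.
\end{enumerate}
\end{rmk}

\begin{rmk}
The continuation takes place over the Novikov field, and we do not discuss convergence over $\C$. We do not remove the degree bound of \cite{FL}, and we do not prove finite generation or treat every Calabi--Yau threefold.
\end{rmk}

\section{Statements of the results}

\subsection{Polarizations}\label{s:pol}
Let $D$ be a Calabi--Yau threefold, let $h=h^{1,1}(D)$, and let $F_g(t)$, $t\in H^2(D)$, be its potentials, including the terms of degree zero. The space $\cH=H^{\ev}(D)$ carries the connection $\nabla=d-dt\,*$ and the flat symplectic form
\[
[\alpha,\beta]=(-1)^k\int_D\alpha\beta\qquad(\alpha\in H^{2k}(D)).
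\]
As $t$ and the scalar $\varpi^0$ vary, the section $\varpi=\varpi^0\cdot1$ sweeps out a Lagrangian cone with tangent space $\cF=H^0\oplus H^2$. Following \cite{BCOV}, we regard the potentials as the functions
\[
(\varpi^0)^{2-2g}F_g(t)\quad(g\ne1),\qquad F_1(t)-\Bigl(\frac{\chi(D)}{24}-1\Bigr)\log\varpi^0
\]
on this cone.

A \emph{polarization} is a Lagrangian complement $I$ of $\cF$. The large volume polarization $I_\infty=H^4\oplus H^6$ is flat, and projection to $\cH/I_\infty$ gives affine coordinates on the cone. For $2g-2+n>0$, let $C^{I_\infty}_{g,n}\in\Sym^n\cF^\vee$ be the $n$-th derivative of the genus $g$ potential in these coordinates.

Identify a polarization $I$ with $\cF^\vee$ by $w\mapsto[\,\cdot\,,w]$. Any other polarization has the form $I'=\{w+\Delta w:w\in I\}$ with $\Delta\in\Sym^2\cF$. The tensors $C^{I'}_{g,n}$ are defined by the \emph{Feynman rule}: sum over the stable graphs of type $(g,n)$, with $C^I$ at the vertices and $\Delta$ on the edges, weighted by $1/|\mathrm{Aut}|$. This rule is transitive.

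Suppose now that $(\varpi^0,t)$ depends on a parameter $x$.

\begin{lem}\label{l:jet}
For every polarization $I$,
\[
C^I_{g,n+1}(\varpi,\dots)=(2-2g-n)C^I_{g,n},\quad C^I_{0,3}(\varpi,\cdot,\cdot)=0,\quad C^I_{1,1}(\varpi)=1-\chi(D)/24 .
\]
If $I$ is flat, then $\partial_xC^I_{g,n}=C^I_{g,n+1}(\nabla_x\varpi,\dots)$ in a flat basis of $\cH/I\cong\cF$. Here $I$ may be defined over any extension of any differential field of definition of the data.
\end{lem}

\begin{proof}
The first identities hold for $I_\infty$, and the Feynman rule preserves them because $2-2g-n$ is additive over the vertices.

For the last identity, use flatness to eliminate the derivative of $I$. What remains is a polynomial identity in the coordinates of $I$. So it suffices to check it on the Zariski dense set of polarizations which are constant in a flat basis at large volume. For these it is the standard fact that the Feynman rule gives the Taylor coefficients of a Gaussian transform \cite{ABK,CI}.
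\end{proof}

For flat $I$ we therefore call the $C^I_{g,n}$ the derivatives of $F^I_g$.

\subsection{Quantum Lefschetz as analytic continuation}
Let $i:D\hookrightarrow X$ be an embedding in a smooth projective fourfold. Choose an integral ample class $\omega$ on $X$ and a character $\eta:H_2(X,\mathbb Z)\to\C^*$, and specialize the Novikov variables by $Q^\beta=\eta^\beta T^{\omega\cdot\beta}$. Put
\[
A=\C[[x,T]]\ \subset\ \B=\C((x))((T)).
\]
The elements of $A$ are bounded analytic functions on the disc $|x|<1$ over $\C((T))$. Those of $\B$ are functions on its boundary.

\begin{thm}\label{t:cont}
Suppose that $h^{3,0}(X)=0$. There are $\varpi^0\in\C(x)[[T]]$ and $t'\in H^2(D)\otimes T\,\C(x)[[T]]$, with $x\varpi^0$ a nonzero constant modulo $T$, having the following property. Define $t$ by
\[
e^{t\cdot\ell}=Q^{i_*\ell}\,x^{-D\cdot\ell}\,e^{t'\cdot\ell}.
\]
Then $\cH\otimes\B$ has a symplectic basis, one half spanning $\cF$ and the other a polarization $I$, in which $\nabla_x$, $\varpi$ and all the $C^I_{g,n}$ have entries in $A[1/f]$. Here $f\in A$ is nonzero and independent of $g$ and $n$.
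\end{thm}

Thus the theory extends meromorphically from the boundary to the disc. To leading order, the class $\ell$ contributes the power $x^{2g-2-D\cdot\ell}$. This is the factor found in the appendix of \cite{FL}, and it has a pole exactly when their recursion applies.

Let $K$ be an algebraic closure of $\C((T))$. For $x_0\in T\C[[T]]$ put $\eps=x-x_0$ and $O=K[[\eps]]$. The inclusion $A[1/f]\subset K((\eps))$ expands all the data at $x_0$. We call the elements of $O$ \emph{regular}.

\begin{thm}\label{t:gap}
Suppose that $X$ is a tower and $D\in|-K_X|$. Then there are $\omega$, $\eta$ and $x_0$ such that the following hold.
\begin{enumerate}
\item The flat sections of $\cH$ over $K((\eps))$ span a hyperplane $\delta^\perp$, with $\delta$ flat. The remaining solution has the form $\delta\log\eps+\text{meromorphic}$. The periods $[\gamma,\varpi]$ of flat sections $\gamma\in\delta^\perp$ are regular, and $[\delta,\varpi]$ has a simple zero.
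\item Let $I$ be a general Lagrangian subspace of flat sections, with basis $\gamma_0,\dots,\gamma_{h-1},\delta$. Then $I$ is a polarization. Use the coordinates $y_j=[\gamma_j,\cdot\,]$ and $a=[\delta,\cdot\,]$. After rescaling $\delta$, the functions
\[
F^I_0-\tfrac12a^2\log a,\qquad F_1^I+\tfrac1{12}\log a,\qquad F^I_g-\frac{B_{2g}}{2g(2g-2)}a^{2-2g}\quad(g\ge2)
\]
have regular partial derivatives of every order $n\ge0$ with $2g-2+n>0$.
\end{enumerate}
\end{thm}

Theorem~\ref{t:cont} is proved in Section~\ref{s:loc}, and Theorem~\ref{t:gap} in Sections~\ref{s:coll} and~\ref{s:gap}.

\subsection{Examples}\label{s:ex}

\begin{ex}
Let $Y$ be a tower of dimension three. A double cover of $Y$ branched along a smooth member of $|-2K_Y|$ is anticanonical in the tower $\Pp(\cO_Y\oplus K_Y^{-1})$. Its normal bundle restricts to twice the canonical class on the ramification divisor. So it is not nef if the branch divisor has a ruled component.

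This covers the resolved double octic arrangements \cite{CS}, including the rigid ones \cite{Me}. It also covers the Borcea--Voisin threefold of any K3 surface $S$ with a non-symplectic involution $\iota$ having fixed points. In that case $S/\iota$ is a rational surface, and $Y$ is a blow-up of $(S/\iota)\times\Pp^1$ along smooth curves.
\end{ex}

\begin{ex}
A Calabi--Yau Weierstrass model over a smooth rational surface is anticanonical in a $\Pp^2$-bundle. Theorem~\ref{t:gap} applies to every resolution obtained by crepant blow-ups of the ambient space along smooth centres, as in \cite{EJK}.
\end{ex}

\begin{ex}
Let $D'$ be a nodal anticanonical divisor in a tower, such that each node lies on a smooth surface $S\subset D'$. A general Weil divisor in the class of $S$ plus a very ample class of high degree is smooth, and passes through the same nodes as $S$. Blowing it up in the ambient space keeps $D'$ anticanonical and resolves these nodes. By repeating this we obtain a small resolution to which Theorem~\ref{t:gap} applies.

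An example is the quintic $\sum x_k^5=5\prod x_k$, whose small resolutions are rigid with $h=25$ \cite{Sch}. It contains the quadric $\sum x_k=\sum x_k^2=0$. This quadric passes through the node $(1,\zeta,\dots,\zeta^4)$, where $\zeta=e^{2\pi\sqrt{-1}/5}$, and the $125$ nodes form one orbit.
\end{ex}

\section{Localization on the master space}\label{s:loc}

\subsection{The master space}
Let $W=\mathrm{Bl}_{D\times0}(X\times\mathbb A^1)$, with exceptional divisor $E$, and let $\C^*$ act on $\mathbb A^1$ with weight $-\lambda$. There are two fixed components. One is $X$, with normal bundle $\cO(-D)$ of weight $-\lambda$. The other is $D$, with normal bundle $\cO(D)\oplus\cO$ of weights $\lambda,-\lambda$.

Unless stated otherwise we set $\lambda=1$. The state space is then
\[
V=H^*(X)\oplus jH^*(D),
\]
where $j$ pulls back to $E$ and pushes forward to $W$. A curve of degree $k$ against $-E$, with class $\beta$ in $X$, has weight $Q^\beta q^k$. We put
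\[
x=\lambda-q=1-q .
\]

The moduli spaces of stable maps to $W$ are proper over $\mathbb A^1$. So each invariant is homogeneous in $\lambda$ with at most a simple pole. For fixed $\beta$ the integer $k$ is bounded below, and the virtual dimension grows with $k$. Hence
\begin{equation}\label{e:poly}
\text{the ancestor correlators of $W$ lie in }\C[q^{\pm1}][[Q]].
\end{equation}
After specializing $Q$ they lie in $A$.

\subsection{Frames}\label{s:frames}
We recall Givental's formalism \cite{Gi,CG} in a convenient form. Coefficients are extended as needed, and the signs for odd classes are understood. Give $\bV=V[[z]]$ the pairing $(f,g)=(f(-z),g(z))_V$ and the connection $\nabla_v=\partial_v-z^{-1}v*_\tau$, where $\tau\in V^{\ev}$ is a formal parameter. We set $\tau=0$ unless it is mentioned. By the divisor equation, $q\partial_q$ is the direction $-E$.

A \emph{frame} is an even isometry $R:U[[z]]\to\bV$, where the pairing on $U$ does not depend on $z$. Each frame has correlators $\langle f_1,\dots,f_n\rangle^R_g$, defined for $f_k\in\bV$ and $2g-2+n>0$. In the standard frame they are the ancestor correlators, with $z$ replaced by the ancestor class. One passes from $R$ to $R'$ by summing over stable graphs, with the correlators of $R$ at the vertices and
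\begin{equation}\label{e:edge}
\frac{1}{z+w}\sum_k\bigl(Ru_k(z)\otimes Ru^k(w)-R'u_k(z)\otimes R'u^k(w)\bigr)
\end{equation}
on the edges. Here $u_k,u^k$ are dual bases.

The correlators are the Taylor coefficients, at the point $\bq=-z\cdot1$, of the logarithm of a potential $\cA^R(\bq)$. In every frame this potential satisfies the string and dilaton equations. It is also annihilated by the quantization of $\nabla$, up to a scalar independent of $\bq$.

Suppose that the characteristic polynomial of some $v*$ splits into coprime factors. The resulting decomposition of the algebra $V$ lifts uniquely to a $\nabla$-stable decomposition of $\bV$, which is orthogonal; see \cite{HYZZ}. We call the pieces \emph{spectral summands}.

\subsection{The localization formula}
In the next statement, a curve in $D$ has weight $Q^{i_*\ell}$ and a curve in $X$ has weight $Q^\beta q^{-D\cdot\beta}$.

\begin{prop}\label{p:loc}
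Over $\C((q))[[Q]][[\tau]]$ there are an invertible change of variables $\tau\mapsto(\tau_D,\tau_X)$ and a frame
\[
R=R_D\oplus R_X:\ H^*(D)[[z]]\oplus H^*(X)[[z]]\longrightarrow\bV_D\oplus\bV_X=\bV
\]
with the following properties.
\begin{enumerate}
\item $R$ identifies $\nabla$ with the pullback of the quantum connections of $D$ and $X$.
\item $\cA^R$ is the product of the ancestor potentials of $D$ at $\tau_D$ and of $X$ at $\tau_X$.
\item At $Q=\tau=0$ the data are power series in $q$. At $q=0$, the frame is the fixed point decomposition, composed on each component with an invertible series in $z$ and $D$. There the $H^2$-part of $\tau_D$ is zero, and that of $\tau_X$ is a multiple of $D$.
\end{enumerate}
\end{prop}

For the direction $q\partial_q$, one adds $\lambda\log q$ to the $H^0$-part of $\tau_D$. Such parts do not affect ancestors, and we ignore them below.

\begin{proof}
This is Givental's localization formula \cite{Gi}, in the form for non-isolated fixed loci derived in \cite{CGT}. The derivation is written there for toric bundles, so we explain why it applies to $W$.

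The moving components of a fixed stable map are covers of fibres of the $\Pp^1$-bundle $E\to D$. Two such covers which meet have tangent weights of the same sign. So the smoothing of any node on a moving component has nonzero weight, and the fixed loci are indexed by the usual graphs \cite[Section 3]{FL}. The vertices carry the theories of $D$ and $X$ twisted by their normal bundles.

Stabilization of the curve contracts all the moving components. Group the graphs according to the vertices which survive stabilization. The remaining vertices form genus zero trees, which serve as tails, legs and edges. The same trees compute the $J$-function, the fundamental solution and the two-point function of $W$. These are the only geometric facts used in \cite{CGT}. They give (1) and (2) for the twisted theories, with a frame which is the fixed point decomposition at $Q=q=\tau=0$.

The quantum Riemann--Roch theorem \cite{CG} removes the twists. Its operator is multiplication by $e^{c/z}$ times an invertible series in $z$ and $D$, where $c$ is a polynomial in $D$. On ancestors it acts by a change of parameter and a change of frame. The $H^2$-part of $c$ is $\pm D$ times the logarithm of the weight of the nontrivial normal line bundle. On $D$ this weight is $1$, which gives (3).
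\end{proof}

Write $1=1_D+1_X$ in $\bV_D\oplus\bV_X$.

\begin{lem}\label{l:rat}
At $\tau=0$, the entries of $R$ lie in $\C(q)[[Q]][[z]]$, and
\[
\tau_D=-D\log x+\tau_D',\qquad\tau_X=D\log(cx)+\tau'_X,\qquad c\in\C^* .
\]
Here $\tau'_D$ and $\tau'_X$ have coefficients in $\C(q)[[Q]]$, and their $H^2$-parts vanish at $Q=0$. At $z=Q=0$, the $H^0$-parts of $xR_D^{-1}1_D$ and $R_X^{-1}1_X$ are nonzero constants.
\end{lem}

\begin{proof}
We use the following observation twice. Let $N$ and $M$ be cup products by even classes, with $N$ nilpotent, and let $k\neq0$. If $Y$ is a matrix power series in $z$, then
\begin{equation}\label{e:unique}
(kz+\operatorname{ad}N)Y=kM\quad\Longrightarrow\quad Y=M=0 .
\end{equation}
Indeed, the only solution in Laurent series is $Y=M/z$.

First let $Q=0$, and keep $\lambda$ as a variable. Only lines in the fibres of $E$ correct the product by $E$, and
\[
E*\alpha=j(i^*\alpha),\qquad E*j\gamma=\lambda\, i_*\gamma+j\bigl((D-x)\gamma\bigr).
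\]
The subspaces $\{\alpha+j(f\,i^*\alpha)\}$ and $\{j\gamma+i_*(g\gamma)\}$ are stable under $zq\partial_q+E*$ if
\[
zq\partial_qf+1+(D-x)f=\lambda Df^2,\qquad zq\partial_qg+\lambda=(D-x+Dg)g .
\]
These equations have unique solutions $f=1/x+\cdots$ and $g=-\lambda/x+\cdots$ in the ring $\C[\lambda,q,x^{-1}][[D,z]]$. They are homogeneous, and at $q=0$ they equal $1/\lambda$ and $-1$. The induced operators on $\alpha$ and $\gamma$ are
\[
zq\partial_q+\lambda Df=zq\partial_q+\frac{\lambda D}{x}+\cdots,\qquad zq\partial_q-x+D+Dg=zq\partial_q-x-\frac{qD}x+\cdots.
\]

The terms displayed give the two logarithms in the statement. An omitted term has the form $\rho\,z^kD^l$, with $l\ge1$ and $k+l\ge2$. Its coefficient $\rho\in\C[\lambda,q,x^{-1}]$ vanishes at $q=0$ and has degree $1-k-l<0$. So the form $\rho\,dq/q$ has no pole except at $x=0$, and it has a rational primitive. Integrating gives a rational pair $(R,\tau')$ which intertwines the connections in the direction $q\partial_q$ and has the initial value in Proposition~\ref{p:loc}(3).

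This initial value determines the pair, order by order in $q$. On the diagonal blocks this follows from \eqref{e:unique}, and on the others from $\lambda\ne0$. The last assertion of the lemma follows by writing $1$ in terms of the two subspaces: modulo $D$ one finds $\alpha=1$ and $\gamma=-f$.

Now let $\beta\neq0$, and take the coefficient of $Q^\beta$ in the intertwining equation for the direction $\omega$. By induction, this is a linear system over $\C(q)$ for the coefficients of $Q^\beta$ in $R$, $\tau_D$ and $\tau_X$. Its homogeneous part has the form \eqref{e:unique}, with $k=\omega\cdot\beta$. So its solution over $\C((q))$ is unique. Any $\C(q)$-linear projection $\C((q))\to\C(q)$ takes solutions to solutions. Hence the solution is rational.
\end{proof}

We now specialize $Q$. By the lemma, Proposition~\ref{p:loc} at $\tau=0$ holds over $\B$.

\subsection{The threefold summand}\label{s:three}
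The algebra $V_D=\bV_D/z$ is local. Let $\chi_D$ be its character. From now on we twist the connection, replacing $v*$ by $v*-\chi_D(v)$. Then $\nabla$ preserves the lattice
\[
\Lambda=R_D\Bigl(\bigoplus_kz^{-k}H^{2k}(D)[[z]]\Bigr).
\]
The quotient $\Lambda/z\Lambda$, with the form $z^3(\,\cdot\,,\cdot\,)$, is $\cH$ with its connection. The point $t$ is as in Theorem~\ref{t:cont}, with $t'$ the $H^2$-part of $\tau_D'$. We let $\varpi$ be the class of $1_D$.

Give $z^kH^l(D)$ the \emph{excess} $k+l/2-1$, and filter $\bV_D$ accordingly. The virtual dimension of the space of $n$-pointed maps to $D$ is $n$. The insertions coming from $\tau'_D$ and from the base point have excess at least $0$. Therefore
\begin{equation}\label{e:excess}
\text{a correlator on $\bV_D$ vanishes if its total excess is positive.}
\end{equation}

Call $\bq\in\bV_D^{\ev}$ \emph{admissible} if it has excess at least $0$, that is, if $\bq\in z\Lambda$. Its \emph{class} is the image of $-\bq/z$ in $\cF$. Call a frame $H^*(D)[[z]]\to\bV_D$ \emph{adapted} if it defines the same lattice $\Lambda$. The image of $z^{-2}H^4\oplus z^{-3}H^6$ is then a polarization.

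Between adapted frames, the edge \eqref{e:edge} has total excess at least $0$. So \eqref{e:excess} holds in all of them, and the potential at an admissible point depends only on its class. In an adapted frame we write $\bq=\sum\bq_kz^k$, and we let $\bq^0_1$ be the $H^0$-part of $\bq_1$.

The next lemma is a version of the comparison of Feynman rules in \cite{CGL}.

\begin{lem}\label{l:feyn}
Let $\cA$ be the potential of $\bV_D$ in an adapted frame with polarization $I$. On admissible points, the Taylor coefficients of $\log(\bq_1^0\cA)$ are the $C^I_{g,n}$.
\end{lem}

\begin{proof}
For $R_D$ this follows from the divisor and dilaton equations. A change of adapted frame is the product of one which preserves the excess and one which differs from the identity by terms raising it. The second has no effect, by \eqref{e:excess}.

On the even part, the first belongs to a parabolic subgroup of $\mathrm{Sp}(\cH)$. On the odd part it is constant. Constant changes of frame have no effect. The unipotent radical is generated by the infinitesimal changes $1-zr$, where $r$ is a symmetric bivector which lowers the degree by $2$. The edge \eqref{e:edge} is then $r$. There are two cases.

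If $r\in\Sym^2H^2$, then $I$ changes by $\Delta=r$, and \eqref{e:edge} gives the Feynman rule.

If $r=1\otimes w+w\otimes1$ with $w\in H^4$, then $I$ does not change. Differentiate the string equation in the direction $w$ and use \eqref{e:excess}. At admissible points this gives
\[
\hbar\,\bq_1^0\,\partial_1\partial_w\cA=-(w,\bq_0)\cA .
\]
So $\cA$ changes by $-(w,\bq_0)\cA/\bq^0_1$, while the coordinate $\bq^0_1$ changes by $(w,\bq_0)$. Their product is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cont}]
Let $\sigma=D-E$. At $T=0$, its eigenvalue is $x$ on $V_D$ and $0$ on $V_X=\bV_X/z$. Multiplication by $\sigma$ is given by algebraic correspondences, so it preserves the difference of the two Hodge degrees. Since $h^{3,0}(X)=h^{4,1}(X)=0$, this difference equals $3$ only on the line $jH^{3,0}(D)$. The eigenvalue $\sigma_D$ on this line lies in $A$, by \eqref{e:poly}. It is congruent to $x$ modulo $T$, so it equals $\chi_D(\sigma)$. Hence the characteristic polynomial of $\sigma$ on $V^{\ev}$ is
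\begin{equation}\label{e:char}
(u-\sigma_D)^{2h+2}P(u),\qquad P\in A[u],\quad P(\sigma_D)\ne0 .
\end{equation}
It follows that $\bV_D$ and $\bV_X$ are spectral summands, defined over $A[1/P(\sigma_D)]$.

By the hard Lefschetz theorem, $H^2(D)$ generates the even quantum cohomology of $D$. So $\Lambda$ is generated by the covariant derivatives of $1_D$, of order at most $3$, in the directions $\tau$. Hence $\Lambda$, $\cH$, $\cF$ and $\varpi$ are defined over some $A[1/f]$.

After enlarging $f$, choose a polarization $I$ over this ring, with a basis $\gamma_0,\dots,\gamma_h$ such that $[\gamma_j,\varpi]=0$ for $j\ge1$. Lift it to an isotropic family in $\Lambda$. Then $z^3\gamma_0,z^2\gamma_1,\dots,z^2\gamma_h$ span an isotropic direct summand of $\bV_D$. They extend to an adapted frame with polarization $I$. Choose also a frame of $\bV_X$. Orthogonalizing in the higher orders of $z$ introduces no new denominators. By \eqref{e:poly} and \eqref{e:edge}, the correlators in the resulting frame lie in $A[1/f]$. Lemma~\ref{l:feyn} finishes the proof.
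\end{proof}

\section{A collision of eigenvalues}\label{s:coll}

We know $\tau'_X$ only up to a bounded error. So we need an eigenvalue of $X$ which such errors cannot disturb.

\subsection{Stable eigenvalues}
Let $L$ be a complete, algebraically closed valued extension of $\C((T))$, with $\val T=1$. An element of $L$ has \emph{constant leading term} if it equals $cT^r(1+\rho)$, with $c\in\C^*$, $r\in\mathbb Q$ and $\val\rho>0$. A class $\tau=\sum\tau_k$, with $\tau_k\in H^{2k}(X;L)$, is \emph{$\nu$-small} if $\val\tau_k>-\nu(k-1)$ for all $k\ge1$. If $\omega-\nu c_1$ is ample, the big quantum product converges at such classes, by the dimension axiom.

The same axiom gives the following \emph{scaling} rule. Replacing $Q^\beta$ by $\kappa^{-c_1\cdot\beta}Q^\beta$ and $\tau_k$ by $\kappa^{k-1}\tau_k$ gives an isomorphic algebra. The eigenvalues of a class in $H^{2k}$ are multiplied by $\kappa^{-k}$, and the integral of an idempotent by $\kappa^{\dim X}$.

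\begin{defn}\label{d:stable}
We say that $X$ has a \emph{stable eigenvalue} if there are an ample rational class $\omega$, a character $\eta$ and a number $\nu>0$, with $\omega-\nu c_1$ ample, such that the following holds for all $L$ and all $\nu$-small $\tau$ and $\xi$. The operator $(c_1+\xi)*_\tau$ on $H^{\ev}(X;L)$ has a simple eigenvalue $u$, with idempotent $e$, such that $\int_Xe$ and all the differences $u'-u$ with the other eigenvalues have constant leading terms.
\end{defn}

\begin{prop}\label{p:stable}
Every tower has a stable eigenvalue.
\end{prop}

\begin{proof}
For $X_0$ take $\omega=c_1$ and $\nu<1$. After scaling by $\kappa=T$, the operator reduces to small quantum multiplication by $c_1$ at $\eta$. So the claim follows from Definition~\ref{d:tower}.

Suppose that $X$ has a stable eigenvalue, with data $(\omega,\eta,\nu)$. Let $\phi:\tilde X\to X$ be a projective bundle, or a blow-up with connected centre. Let $\tilde q$ be the Novikov variable of a line in a fibre, and $m$ its anticanonical degree. Put $c_\phi=c_1(\tilde X)-\phi^*c_1(X)$, and write the Novikov variables of $\tilde X$ as $Q^{\phi_*\beta}\tilde q^{\,c_\phi\cdot\beta/m}$.

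We use the following part of \cite[Theorem 5.18]{Ir} and \cite[Theorem 5.1]{IK}. Grade the ring $\C((\tilde q^{-1/2m}))[[Q,\tilde\tau]]$ by $\deg\tilde q=m$, $\deg Q^\beta=c_1(X)\cdot\beta$ and $\deg\tilde\tau_k=1-k$. Over this ring, the quantum $D$-module of $\tilde X$ has an orthogonal summand which is the pullback of that of $X$ by a homogeneous map $\tau(\tilde\tau)$. This map respects the Euler fields. The component $\rho$ of the unit in this summand, taken at $z=0$, is homogeneous. Moreover, at $Q=\tilde\tau=0$:
\begin{itemize}
\item the $H^2$-part of $\tau$ is constant, and we absorb it into the character;
\item the $H^0$-part of $\rho$ is a nonzero monomial in $\tilde q$;
\item $c_1(\tilde X)*$ has a single eigenvalue on the summand, which does not occur on its complement.
\end{itemize}

Take $\tilde\omega=\phi^*\omega+\mu c_\phi$, with $0<\mu<\nu$ small and rational, and take $\tilde\nu<\mu$ small. Let $\tilde\tau$ and $\tilde\xi$ be $\tilde\nu$-small. We may assume that their $H^0$-parts vanish. A monomial of degree $d$ in $\tilde q,Q,\tilde\tau$ then has valuation at least $\mu d$, with equality only for powers of $\tilde q$. Only finitely many monomials of degree $d$ have valuation below a given bound. So the series above converge, and $\tau$ is $\nu$-small.

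The class $c_1(\tilde X)+\tilde\xi$ is the Euler field plus a $\tilde\nu$-small class. By the same estimate, its image under $d\tau$ is $c_1(X)$ plus a $\nu$-small class. Hence the summand contains an eigenvalue $u$ and an idempotent $e$ as in Definition~\ref{d:stable}.

After scaling by $T^\mu$, the operator reduces to $c_1(\tilde X)*$ at $Q=\tilde\tau=0$. So the differences between $u$ and the eigenvalues on the complement have constant leading terms. Finally, let $\chi$ be the character of $e$. The integral over $\tilde X$ of the corresponding idempotent is $\chi(\rho)^2\int_Xe$. After scaling by $T^\mu$, the product of $X$ reduces to the cup product. Hence $\val\chi(\gamma)>\mu k$ for $\gamma\in H^{2k}(X;\C)$ and $k\geq1$. It follows that $\chi(\rho)$ has constant leading term.
\end{proof}

\subsection{From the boundary to the disc}
From now on $X$ is a tower and $D\in|-K_X|$. We take $\omega$ and $\eta$ from Proposition~\ref{p:stable}. Replacing $\omega$ by a multiple amounts to adjoining a root of $T$, and we do this freely. Let $L$ be the completed algebraic closure of $\B$.

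\begin{lem}\label{l:hensel}
Let $P\in A[u]$ be monic, with a simple root $u_1\in L$. Suppose that $u'-u_1$ has constant leading term for every other root $u'$. Then $u_1\in A$, after adjoining a root of $T$.
\end{lem}

\begin{proof}
We use induction on the degree, which we may assume is at least $2$. Translate $u$ by the mean of the roots, which lies in $A$. Then rescale it by $T^r$, where $r$ is the least valuation of a difference $u'-u_1$. The new polynomial has coefficients in $A[1/T]$ of nonnegative valuation, hence in $A$. Modulo $T$ its roots are constant and not all equal. By Hensel's lemma, $u_1$ is a root of a proper monic factor over $A$.
\end{proof}

\begin{prop}\label{p:coll}
The algebra $V_X$ has a one-dimensional factor over the fraction field of $A$, with idempotent $e$ and character $\chi_1$, and there is a point $x_0\in T\C[[T]]$ at which:
\begin{enumerate}
\item $\chi_1(\sigma)=\sigma_D$, and this is a simple root of the polynomial $P$ in \eqref{e:char};
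\item $\chi_1(E)-\chi_D(E)$ has a simple zero;
\item $(e,e)$ has a pole of order exactly $4$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\kappa=cx/q$. Since $D=c_1(X)$, Lemma~\ref{l:rat} says that $V_X$ is the quantum cohomology of $X$ at $\tau_X'$, with Novikov variables $\kappa^{c_1\cdot\beta}Q^\beta$. The class $\sigma$ corresponds to the derivation which multiplies $Q^\beta q^k$ by $D\cdot\beta+k$. Applying it to these parameters shows that $\sigma$ acts on $V_X$ as multiplication by
\[
-\frac qx\,(c_1+\xi).
\]
Here $\xi$ and $\tau_X'$ have nonnegative valuation, and their $H^2$-parts have positive valuation. So they are $\nu$-small, and they remain so after scaling by $\kappa$.

The product $-(q/x)\kappa$ is constant. Therefore $P$ has a simple root $\sigma_1$ as in Lemma~\ref{l:hensel}, and $\sigma_1\in A$. Write $P=(u-\sigma_1)P_1$. Then $P_1(\sigma_1)\in A$ has constant leading term, so it is a unit of $A[1/T]$. The factor of $V_X$ belonging to $\sigma_1$ has one-dimensional even part. Products of odd elements are nilpotent and the pairing is nondegenerate, so it has no odd part.

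Let $\rho$ be $R_X^{-1}1_X$ at $z=0$. The number $(e,e)$ equals $\chi_1(\rho)^2$ times the integral over $X$ of the idempotent. By Lemma~\ref{l:rat}, $\chi_1(\rho)$ has constant leading term. So by scaling,
\begin{equation}\label{e:wind}
(x/q)^4\,(e,e)\ \text{ has constant leading term.}
\end{equation}

Let $v$ be $\sigma$ or $E$, and put $d_v=\chi_1(v)-\chi_D(v)$. This element of the fraction field is integral over $A$, so it lies in $A$. It is congruent to $\pm x$ modulo $T$. Hence it has exactly one zero in the disc, and the zero is simple.

Since $D$ has dimension three, $(v-\chi_D(v))^4$ vanishes on $V_D$. Thus
\[
P_1(\sigma)\,(v-\chi_D(v))^4=P_1(\sigma_1)\,d_v^4\,e .
\]
Pairing with $1$ shows that $d_v^4(e,e)\in A[1/T]$. By \eqref{e:wind} it is a unit of this ring. So $d_\sigma$ and $d_E$ have the same zero $x_0$, and the three assertions follow.
\end{proof}

\section{The gap}\label{s:gap}

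We expand everything at $x_0$ and put $\cO=O[[z]]$. We write $\nabla$ for the twisted derivative in the direction $\partial_x$, which is the direction $E/q$, and we put $\theta=z\nabla$.

Over $O$, split off the spectral summand of $\bV$ on which $\sigma$ reduces to $\sigma_D(x_0)$. Let $\bV_r$ be its complement and $\bV_c$ its even part. Over $K((\eps))$, its odd part is that of $\bV_D$, and
\[
\bV_c=\bV_D^{\ev}\oplus\bV_1 ,
\]
where $\bV_1$ is the spectral summand of $e$. So $\bV_c$ has rank $2h+3$. Let $\one$ be the component of the unit in $\bV_c$.

By Proposition~\ref{p:point} in the appendix, $\bV_1$ has a unit vector $\be$ with the following properties. First, $\theta\be=p\,\be$ with $p\in K((\eps))$. Second, in any frame made of $\be$ and frames of $\bV_D$ and $\bV_r$, the potential is a product of three factors. The factor on $\bV_1$ is the Witten--Kontsevich potential.

Let $\pi$ denote the coefficient of $\be$. Then $\pi\theta=\vartheta\pi$, where $\vartheta=z\partial_\eps+p$. Put $\varphi=\pi(\one)=\sum\varphi_kz^k$ and $b=\varphi_0$, so that $b^2=(e,e)$. By Proposition~\ref{p:coll},
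\[
p=p_1\eps+\cdots,\qquad b=b_0\eps^{-2}+\cdots,\qquad p_1b_0\ne0 .
\]

\subsection{A normal form}

\begin{lem}\label{l:nf}
The vectors $\one,\theta\one,\dots,\theta^4\one$ extend to an $\cO$-basis of $\bV_c$ by vectors $g_j,g_j'$, $1\le j<h$, with the following properties. Put
\[
m=(m_0,m_1,\dots)=(\one,\nabla\one,\nabla^2\one,\nabla^3\one,\ z^{-1}g_j,\ z^{-2}g'_j).
\]
Then the components of $m$ in $\bV_D[1/z]$ form a basis of $\Lambda$, and
\begin{equation}\label{e:nf}
\nabla m=Gm+B\,\nabla^4\one,\qquad z\nabla^5\one=\tilde p\,\nabla^4\one+w\cdot m .
\end{equation}
Here $G,B,w,\tilde p$ have entries in $\cO$. Modulo $z$, we have $\tilde p=p$, and $B$ is the coordinate vector of index $3$.
\end{lem}

\begin{proof}
Modulo $z$, we have $(\one,\theta^k\one)=p^kb^2$ for $k\ge4$. This is a unit for $k=4$, and it vanishes at $\eps=0$ for $k>4$. So the Gram matrix of $\one,\dots,\theta^4\one$ is invertible over $\cO$. Let $N$ be the orthogonal complement of these vectors.

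Modulo $z$, the pairing $(\one,\theta^3\one)$ is regular while $p^3b^2$ is not. Hence $[\varpi,\nabla^3\varpi]\neq0$. It follows that $\theta^k1_D$ has a nonzero leading term in $H^{2k}(D)$, for $k\le3$. Over $K((\eps))$, the space $N/zN$ is the orthogonal complement of these four vectors in $V_D^{\ev}$. So its graded pieces for the degree filtration lie in $H^2$ and $H^4$, and each has rank $h-1$. Choose an $\cO$-basis $g_j,g_j'$ of $N$ in which the $g'_j$ reduce to elements of $H^{\ge4}$.

Let $g\in N$, with component $g_D\in z\Lambda$. We have $(\Lambda,\Lambda)\subset z^{-3}K((\eps))[[z]]$, and $\theta^41_D\in z^4\Lambda$. So the equation $(g,\theta^4\one)=0$ shows that $z^2$ divides $\pi(g)$. The equation $(g,\theta^3\one)=0$ then shows that the image of $g_D/z$ in $\cH$ is orthogonal to $\nabla^3\varpi$. For $g=g'_j$ this image is a multiple of $\varpi$, so it is zero. Thus the components of $m$ lie in $\Lambda$. They form a basis, as one sees from their leading terms.

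It follows that $m$ and $\nabla^4\one$ form a basis of the lattice $\Lambda\oplus z^{-4}\bV_1$ over $K((\eps))[[z]]$. This lattice is stable under $z\nabla$. For $k\neq3$ the vector $m_k$ lies in $\Lambda\oplus z^{-2}\bV_1$, so $\nabla m_k$ lies in $\Lambda\oplus z^{-3}\bV_1$. This gives \eqref{e:nf} and the form of $B$. The coefficients lie in $K((\eps))[[z]]\cap\cO[1/z]=\cO$. Finally, $\theta^5\one\equiv p\,\theta^4\one$ modulo $z$, which gives $\tilde p$.
\end{proof}

\begin{lem}\label{l:phi}
At $\eps=z=0$ we have $w_3=2p_1$. Moreover
\[
\varphi_k=b\,(2k+1)!!\,(p_1\eps^2)^{-k}\,\bigl(1+O(\eps)\bigr).
\]
\end{lem}

\begin{proof}
Give $\eps$ weight $1$ and $z$ weight $2$. The operator $\vartheta$ is invertible on $K((\eps))[[z]]$, and its leading part has weight $1$. Put $y=\vartheta^4\varphi$, and apply $\pi$ to \eqref{e:nf}.

The first equation expresses $z^4\pi(m_k)$, for $k\geq4$, as an operator applied to $y$. This operator is divisible by $z^2$ and has weight at least $2$. The second equation then becomes
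\[
\partial_\eps y=(w_3\vartheta^{-1}+\mathcal L)\,y,
\]
where $\mathcal L$ is an operator on $K((\eps))[[z]]$ of weight at least $0$.

Write $y=\sum y_kz^k$. The function $y_0=p^4b$ vanishes to order exactly $2$, and this gives $w_3=2p_1$ at the origin. For $k\ge1$, the equation for $y_k$ has leading operator $\partial_\eps-2/\eps$, which is injective on the powers $\eps^n$ with $n\ne2$. By induction, $y$ has weight at least $2$. Its part of weight $2$ is determined by $y_0$ and by the equation $\partial_\eps y=2p_1\vartheta^{-1}y$, with $p$ replaced by $p_1\eps$.

This last equation is solved by $y=\vartheta^2(1)=p_1z+p_1^2\eps^2$. So in leading weight $\vartheta^2\varphi$ is constant. Substitution shows that $\eps^{-2}\sum(2k+1)!!\,(z/p_1\eps^2)^k$ has this property.
\end{proof}

\subsection{Flat sections}
Let $\bS\subset\Lambda$ be the $K[[z]]$-module of flat sections.

\begin{lem}\label{l:flat}
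Theorem~\ref{t:gap}(1) holds. Moreover:
\begin{enumerate}
\item $\bS\subset\bV_c[1/z]$, that is, its elements have no poles in $\eps$. The quotient $\bS/z\bS$ is the space of flat sections of $\cH$.
\item A flat section of $\cH$ can have arbitrary pairings at $\eps=0$ with the images of the $m_k$, $k\ne3$.
\item $\delta$ lifts to an element of $\bS$ which is orthogonal to $\bS$.
\end{enumerate}
\end{lem}

\begin{proof}
A flat linear form on $\bV_c[1/z]$ is given by its values $Y$ on $m$ and $y$ on $\nabla^4\one$, subject to
\[
\partial_\eps Y=GY+By,\qquad z\,\partial_\eps y=\tilde py+w\cdot Y .
\]
We claim that there is a unique solution over $\cO$ with prescribed values $Y_k|_{\eps=0}$ for $k\ne3$. It is enough to prove this modulo $z$, with inhomogeneous terms allowed. The constant term of the second equation determines $Y_3(0)$, because $w_3(0)\ne0$. The first equation expresses the coefficient of $\eps^{n+1}$ in $Y$ through the coefficient of $\eps^n$ in $y$ and earlier terms. The coefficient of $\eps^{n+1}$ in the second equation then determines that of $\eps^n$ in $y$, which occurs with the factor $p_1(1+\frac2{n+1})\ne0$. This proves the claim.

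These linear forms vanish on $\be$, since $z\partial_\eps f=pf$ has no nonzero solution in $K((\eps))((z))$. So they have the form $z^3(\gamma,\cdot\,)$ with $\gamma\in\bS\cap\bV_c[1/z]$. They give $2h+1$ independent flat sections of $\cH$, with regular periods.

Modulo $z$ the system is $\partial_\eps Y=(G-Bw/p)Y$. Its residue has one nonzero eigenvalue, namely $-2$. So the last solution is $\eps^{-2}(B+\cdots)$ plus $\log\eps$ times a regular solution. Since $Y_{k+1}=\partial_\eps Y_k$ for $k\le2$, it has
\[
Y_1=-\log\eps+O(1),\qquad Y_0=\text{const}-\eps\log\eps+O(\eps).
\]
The coefficient $\delta$ of $\log\eps$ is therefore nonzero, and its period has a simple zero. Pairings of solutions are constant, so $\delta$ is orthogonal to the other $2h+1$ solutions. This proves Theorem~\ref{t:gap}(1). Since $\bS/z\bS$ injects into the flat sections of $\cH$, it also proves (1) and (2).

Modulo $z$, the form $z^3(\,\cdot\,,\cdot\,)$ on $\bS$ has radical $K\delta$. If (3) fails, this form is nondegenerate over $K((z))$. Then the orthogonal complement of $\bS$ in $\Lambda[1/z]$ is a complementary $\nabla$-stable line. The trace of $\theta$ on $\bV_c$ lies in $p+z\cO$, and $\theta\be=p\,\be$. So the determinant of $\Lambda[1/z]$ has a flat section, and hence so does this line. Then $\bS$ has rank $2h+2$, which is a contradiction.
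\end{proof}

\subsection{Regularity}
The images of $\one,\nabla\one,z^{-1}g_j$ form a basis of $\cF$. Pairing with them at $\eps=0$ maps the flat sections of $\cH$ onto $K^{h+1}$. The kernel has dimension $h$ and does not contain $\delta$. A general Lagrangian in $\delta^\perp/\delta$ is transverse to the image of this kernel. So for general $I$,
\begin{equation}\label{e:inv}
\text{the matrix pairing $\gamma_0,\dots,\gamma_{h-1},\delta$ with $\one,\nabla\one,z^{-1}g_j$ is invertible over $O$.}
\end{equation}
In particular $I$ is a polarization. We fix such an $I$, and we now build two frames from it.

By Lemma~\ref{l:flat}(3), $I$ lifts to an isotropic direct summand of $\bS$. Take the $\cO$-linear combinations of the corresponding linear forms which are dual to $\one,\nabla\one,z^{-1}g_j$, and divide all but the first by $z$. The resulting forms take values in $\cO$ on the basis of Lemma~\ref{l:nf}, and they are dual to $\one,\theta\one,g_j$. So they are the pairings with vectors $v_0,\dots,v_h$ which span an isotropic direct summand $\bI\subset\bV_c$ \emph{over $\cO$}. This summand is stable under $\theta$ and lies in $\bV_D$. We have $v_0\in z^3\Lambda$ and $v_j\in z^2\Lambda$, so all its elements have positive excess.

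Choose a decomposition $\bV_c=\bI\oplus\cO\bs\oplus\bI'$. Here $\bs$ is a unit vector orthogonal to the other two summands, and $\bI'$ is isotropic, with basis $v^j$ dual to the $v_j$. Both $\bs$ and $\be$ generate $\bI^\perp/\bI$ over $K((\eps))[[z]]$. So $\bs\equiv\rho(z)\be$ modulo $\bI$, with $\rho(z)\rho(-z)=1$. The operator $\theta$ on $\bI^\perp/\bI$ is regular, so $\partial_\eps\log\rho$ is regular. Since $\rho(0)=\pm1$, the series $\rho$ is itself regular. We may therefore assume that $\bs\equiv\be$ modulo $\bI$.

The \emph{regular frame} consists of $v_j,\bs,v^j$, together with frames over $\cO$ of the odd part and of $\bV_r$. By \eqref{e:poly}, its correlators with inputs in $\bV\otimes O$ are regular.

To obtain the \emph{split frame}, replace $\bs$ by $\be$. Also replace the $v^j$ by their projections to $\bV_D$, corrected by elements of $\bI$ so that they span an isotropic subspace. On $\bV_D$ this frame is adapted, with polarization $I$.

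\begin{lem}\label{l:same}
On elements of $\bV_c$ whose component in $\bV_D$ is admissible, and on elements of $\bV_r$, the regular and split frames have the same correlators.
\end{lem}

\begin{proof}
The edge \eqref{e:edge} from the split frame to the regular frame lies in $\bI\otimes\bI^\perp+\bI^\perp\otimes\bI$, where $\bI^\perp=\bI\oplus\bV_1$. So a graph with an edge has a vertex with an input from $\bI$. Only the components in $\bV_D$ contribute at this vertex, and all of them have excess at least $0$. The vertex vanishes by \eqref{e:excess}.
\end{proof}

\begin{prop}\label{p:reg}
Every partial derivative of $F^I_g$ which involves at least one $\partial/\partial y_j$ is regular.
\end{prop}

\begin{proof}
The vectors $z\one,\theta\one,g_j$ are regular, and their components in $\bV_D$ are admissible. By \eqref{e:inv}, their classes span the same $O$-lattice as $\partial/\partial y_j$ and $\partial/\partial a$. So every coordinate vector is the class of the $\bV_D$-component of a regular vector.

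For $\partial/\partial y_j$ we can do better. Modulo $I$, this vector is the image of some $\gamma\in\bS$, since it is orthogonal to $\delta$. By Lemma~\ref{l:flat}(1), $-z\gamma$ has no poles in $\eps$. Let $f$ be obtained from $-z\gamma$ by deleting its component along $\bI$ in the regular frame. Since $z\Lambda\subset\bV_D+\bI[1/z]$, the vector $f$ has no poles in $z$ either. Thus $f$ is regular, \emph{lies in $\bV_D$}, and is admissible with class $\partial/\partial y_j$.

In the split frame, only $\bV_D$ contributes to a correlator with the input $f$. So the proposition follows from Lemmas~\ref{l:same} and~\ref{l:feyn}. The extra term $\log\bq_1^0$ has regular derivatives, because $\bq_1^0$ is given by pairing with $v_0$ and equals $-1$ at the base point.
\end{proof}

\subsection{End of the proof}
Write $\equiv$ for equality modulo $O$, and $a=a_1\eps+\cdots$. For $g\ge2$, Lemma~\ref{l:jet} and Proposition~\ref{p:reg} give
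\[
a\,\partial_aF^I_g\equiv(2-2g)F_g^I,\qquad\partial_\eps F^I_g\equiv(\partial_\eps a)\,\partial_aF_g^I .
\]
Hence $\partial_\eps(a^{2g-2}F^I_g)\in a^{2g-3}O$, and so
\[
F_g^I\equiv c_g\,a^{2-2g}\quad\text{for some }c_g\in K .
\]
The same two results give $\partial_aF^I_1\equiv c_1/a$ and $\partial_a^3F^I_0\equiv c_0/a$. Differentiating along $\eps$, and using Proposition~\ref{p:reg} again, gives the corresponding statements for all higher derivatives. It remains to find the constants.

Let $\langle\cdots\rangle^{\mathrm{pt}}_g$ denote the Taylor coefficients of the Witten--Kontsevich free energy at $\bq=-z\varphi$. The factor $\bV_r$ has regular correlators: for $n\geq1$ this is Lemma~\ref{l:same}, and for $n=0$ it follows from the dilaton equation. So by Lemma~\ref{l:same}, the polar part of a correlator of $D$ is opposite to that of the point.

The regular vector $-\theta\one$ has class $\nabla\varpi$. By Lemma~\ref{l:phi}, its coefficient of $\be$ is
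\[
-\vartheta\varphi=-pb-z\,\frac b\eps\bigl(1+O(\eps)\bigr)+O(z^2).
\]

\emph{Genus zero.} We have $\langle1,1,1\rangle^{\mathrm{pt}}_0=1/b$. So $C^I_{0,3}(\nabla\varpi,\nabla\varpi,\nabla\varpi)\equiv p^3b^2$, that is, $c_0a_1^2=p_1^3b_0^2$. We rescale $\delta$ so that $c_0=1$.

\emph{Genus one.} We have $\langle1\rangle^{\mathrm{pt}}_1=-\varphi_1/24b^2$ and $\langle z\rangle^{\mathrm{pt}}_1=1/24b$. So
\[
\langle-\vartheta\varphi\rangle^{\mathrm{pt}}_1\equiv\frac{3-1}{24\,\eps},\qquad c_1=-\frac1{12}.
\]

\emph{Genus $g\ge2$.} Let $k_g$ be the value of the genus $g$ Witten--Kontsevich free energy at $\bq=-\sum_{k\geq0}(2k+1)!!\,z^{k+1}$. By Lemma~\ref{l:phi} and the dimension constraint, the leading term of $\langle\ \rangle_g^{\mathrm{pt}}$ is
\[
k_g\,(b_0\eps^{-2})^{2-2g}(p_1\eps^2)^{3-3g}=k_g\,(a_1\eps)^{2-2g}.
\]
Hence $c_g=-k_g$.

By \cite[Section 2.1]{KN} and the dilaton equation, $k_g$ is the free energy of topological recursion on the curve $(\zeta^2/2,\ \zeta/(1-\zeta^2))$. This is the Bessel curve, with residues $\pm\frac12$. For residues $\pm\mu$, the free energy of the Bessel curve is $-\frac{B_{2g}}{2g(2g-2)}(2\mu)^{2-2g}$ \cite{IKT}. Therefore
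\[
c_g=\frac{B_{2g}}{2g(2g-2)} .
\]
As a check,
\[
c_2=\int_{\bM_2}\Bigl(69\kappa_3-\frac{63}2\kappa_1\kappa_2+\frac92\kappa_1^3\Bigr)=\frac{69}{1152}-\frac{63}{480}+\frac{387}{5760}=-\frac1{240}.
\]
This proves Theorem~\ref{t:gap}, and with it Theorem~\ref{t:main}.\qed

\appendix
\section{On factors of rank one}

Teleman's theorem \cite{Te} does not apply to $X$, whose quantum cohomology need not be semisimple. His method still splits off a one-dimensional factor. In the next lemma, no unit axiom is imposed on a cohomological field theory, and changes of frame act on classes by the graph sum \eqref{e:edge}.

\begin{lem}\label{l:split}
Let $\Omega$ be a cohomological field theory over a local $\C$-algebra. Suppose that its Frobenius algebra is the product of a factor of rank one, with idempotent $e$, and a factor $V'$. Then there is a frame in which $\Omega$ is a direct sum of theories on the two factors.
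\end{lem}

\begin{proof}
Call a list of inputs \emph{mixed} if each input is $e$ or lies in $V'$, and both kinds occur. Suppose that all classes with mixed inputs vanish in real degrees less than $k$. This is true for $k=1$. Let $\phi$ be their part of degree $k$. On a boundary stratum, $\phi$ is a sum of terms with exactly one mixed vertex. That vertex carries $\phi$, and the others carry classes of degree zero. We shall remove $\phi$ by a change of frame of order $z^{k/2}$.

For $G$ large, the cohomology of $\mathcal M_{G,n}$ in a given range of degrees is a polynomial ring in the $\kappa$ and $\psi$ classes \cite{Lo,MW}. Consider the restriction of $\phi$ to $\mathcal M_{G,n}$, with at least two inputs equal to $e$. We can compute it on the circle bundle around a divisor of curves with two components of large genus. There the $\kappa$ classes become the sums of those of the two components.

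If two inputs lie in $V'$, we distribute the markings so that both components are mixed. This shows that the restriction is zero. Suppose that only one input $v$ lies in $V'$. We put $v$ and at least one $e$ on one component, and the other inputs $e$ on the other. Then only the first component can carry $\phi$. So the restriction involves neither the $\kappa$ classes nor the $\psi$ classes at the inputs $e$. It equals $r(v)\psi_v^{k/2}$ times the degree zero class with all inputs $e$, for a linear form $r$ independent of $G$ and $n$. It is zero if $k$ is odd. An off-diagonal change of frame of order $z^{k/2}$ makes $r$ zero.

We now show that $\phi_{g,n}=0$, by induction on $2g-2+n$. At an input $e$, attach a curve of large genus $G$ with two new inputs $e$. Let $U\subset\bM_{g+G,n+1}$ be the open set where the two new markings lie on one component of geometric genus at least $G$. Stratify $U$ by the topological types of this component and of the connected pieces of its complement. Each stratum is a finite quotient of a product $\mathcal M_{G',n'}\times\prod\bM_{g_l,n_l}$. The Euler class of its normal bundle is a product of factors $-\psi-\psi'$, with $\psi$ on $\mathcal M_{G',n'}$. So it is not a zero divisor in our range of degrees. By the Gysin sequences, a class of degree $k$ on an open union of strata vanishes if it vanishes on each stratum.

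On all strata except the closed stratum $\mathcal M_{G,3}\times\bM_{g,n}$, we have $2g_l-2+n_l<2g-2+n$. So $\phi$ vanishes on them, by induction and by the previous step. Hence $\phi|_U$ is a pushforward from the closed stratum, and its restriction to that stratum is divisible by $\psi+\psi'$. But this restriction is an invertible multiple of $1\otimes\phi_{g,n}$. Since $\psi$ is a free variable, $\phi_{g,n}=0$.
\end{proof}

\begin{prop}\label{p:point}
Let $e$ be the idempotent of a one-dimensional factor of $V_X$, and let $\bV_X=\bV_1\oplus\bV_r$ be the corresponding spectral decomposition. After adjoining $(e,e)^{1/2}$, the summand $\bV_1$ has a unit vector $\be$ with the following properties.
\begin{enumerate}
\item $z\nabla\be$ is a multiple of $\be$, by a factor independent of $z$.
\item In any frame made of $\be$ and a frame of $\bV_r$, the potential of $\bV_X$ is the product of the Witten--Kontsevich potential and a potential on $\bV_r$.
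\end{enumerate}
\end{prop}

\begin{proof}
The data are algebraic over the fraction field of $\C[q^{\pm1}][[T]]$. So we may work over an algebraic closure of $\C((q))((T))$, keeping the formal parameter $\tau$. By Proposition~\ref{p:loc}, the correlators of $\bV_X$ come from a translation of the Gromov--Witten theory of $X$. This is a cohomological field theory, and Lemma~\ref{l:split} applies to it.

By \cite{Te}, a further change of frame turns the summand of rank one into a rescaled exponential of $\kappa$ classes. Its correlators are then the Taylor coefficients of the Witten--Kontsevich free energy at some point; see \cite[Section 2.1]{KN}. The dilaton equation identifies this point with the component of $-z\cdot1$. Let $\be$ be the frame vector obtained in this way.

Write the connection matrix in this frame as a block diagonal multiple of $z^{-1}$ plus $\sum_{k\ge0}r_kz^k$. We use the fact that the quantization of $\nabla$ annihilates the potential. Suppose that $r_k$ is the first coefficient which is not block diagonal. Consider the genus zero correlator with $k+2$ inputs $\be$ and one input $v$ from the other summand. The only contribution to it is a nonzero multiple of $(\be,r_kv)\int_{\bM_{0,k+3}}\psi^k$. So $r_k$ is block diagonal after all. Hence our decomposition is the spectral one.

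On the line spanned by $\be$, the series $\sum r_kz^k$ is odd. The Witten--Kontsevich potential does not depend on the parameters, and it satisfies the string equation. So the quantization of this series annihilates it, up to a scalar. By Mumford's formula, $z^{2l-1}$ acts as a nonzero multiple of the Hodge class $\mathrm{ch}_{2l-1}$. This class vanishes in genus less than $l$, and $\int_{\bM_{l,1}}\mathrm{ch}_{2l-1}\psi^{l-1}\ne0$ \cite{FP}. Hence the series is zero, which proves (1).

The same argument shows that (2) determines $\be$ up to sign. So $\be$ is defined over the field stated.
\end{proof}

\begin{thebibliography}{CGYZ}

\bibitem[ABK]{ABK} M.~Aganagic, V.~Bouchard and A.~Klemm, \emph{Topological strings and (almost) modular forms}, Comm. Math. Phys. 277 (2008).

\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).

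\bibitem[Br]{Br} A.~Brini, \emph{Conifold gap and all genus mirror symmetry for local $\Pp^2$}, preprint, 2025.

\bibitem[CEI]{CEI} \emph{On the limiting behavior of categorical enumerative invariants}, arXiv:2612.30323.

\bibitem[CGL]{CGL} H.-L.~Chang, S.~Guo and J.~Li, \emph{BCOV's Feynman rule of quintic $3$-folds}, arXiv:1810.00394.

\bibitem[CGYZ]{CGYZ} H.-L.~Chang, S.~Guo, L.~You and H.~Zhang, \emph{Conifold gap for the quintic threefold}, arXiv:2609.13921.

\bibitem[CG]{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem[CGT]{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).

\bibitem[CI]{CI} T.~Coates and H.~Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).

\bibitem[CS]{CS} S.~Cynk and T.~Szemberg, \emph{Double covers and Calabi--Yau varieties}, Banach Center Publ. 44 (1998).

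\bibitem[EJK]{EJK} M.~Esole, P.~Jefferson and M.~J.~Kang, \emph{Euler characteristics of crepant resolutions of Weierstrass models}, Comm. Math. Phys. 371 (2019).

\bibitem[FP]{FP} C.~Faber and R.~Pandharipande, \emph{Logarithmic series and Hodge integrals in the tautological ring}, Michigan Math. J. 48 (2000).

\bibitem[FL]{FL} H.~Fan and Y.-P.~Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in all genera}, with an appendix joint with E.~Schulte-Geers, Geom. Topol. 23 (2019).

\bibitem[FCCZ]{FCCZ} B.~Fang, J.~Chen, L.~Chen and Z.~Zong, \emph{Conifold gap theorem for topological recursion}, arXiv:2608.11960.

\bibitem[GV]{GV} D.~Ghoshal and C.~Vafa, \emph{$c=1$ string as the topological theory of the conifold}, Nuclear Phys. B 453 (1995).

\bibitem[Gi]{Gi} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[GJR]{GJR} S.~Guo, F.~Janda and Y.~Ruan, \emph{Structure of higher genus Gromov--Witten invariants of quintic $3$-folds}, arXiv:1812.11908.

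\bibitem[HYZZ]{HYZZ} T.~Hinault, T.~Y.~Yu, C.~Zhang and S.~Zhang, \emph{Decomposition and framing of F-bundles and applications to quantum cohomology}, arXiv:2411.02266.

\bibitem[HKQ]{HKQ} M.-X.~Huang, A.~Klemm and S.~Quackenbush, \emph{Topological string theory on compact Calabi--Yau: modularity and boundary conditions}, Lecture Notes in Phys. 757 (2009).

\bibitem[Ir]{Ir} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[IK]{IK} H.~Iritani and Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem[IKT]{IKT} K.~Iwaki, T.~Koike and Y.~Takei, \emph{Voros coefficients for the hypergeometric differential equations and Eynard--Orantin's topological recursion, Part II}, J. Integrable Syst. 4 (2019).

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

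\bibitem[KN]{KN} M.~Kazarian and P.~Norbury, \emph{Polynomial relations among kappa classes on the moduli space of curves}, arXiv:2112.11672.

\bibitem[Lo]{Lo} E.~Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. 5 (1996).

\bibitem[MW]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[Me]{Me} C.~Meyer, \emph{Modular Calabi--Yau threefolds}, Fields Inst. Monogr. 22, 2005.

\bibitem[Sch]{Sch} C.~Schoen, \emph{On the geometry of a special determinantal hypersurface associated to the Mumford--Horrocks vector bundle}, J. Reine Angew. Math. 364 (1986).

\bibitem[Te]{Te} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Wa]{Wa} J.~Wang, \emph{A mirror theorem for Gromov--Witten theory without convexity}, arXiv:1910.14440.

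\end{thebibliography}

\end{document}
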